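\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\Sc}{\mathcal S}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\p}{\mathfrak p}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\numberwithin{equation}{section}
\title[Density of Kloosterman integrals]{Density of Kloosterman orbital integrals on homogeneous spaces over local fields}
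\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a local field of characteristic zero, and let $\psi$ be a generic character of a maximal unipotent subgroup $N$. We prove that, on every unimodular quasi-affine homogeneous space of $G$, the regular Kloosterman orbital integrals span a dense subspace of the $(N,\psi)$-equivariant distributions. For spherical varieties of quasi-split $p$-adic groups this was conjectured by Aizenbud, Gourevitch and Sayag. Our theorem also covers Archimedean fields, non-quasi-split groups, non-spherical spaces and unitary twists. We attach an equivariant distribution to each test function and show that it cannot be supported on a proper subvariety. Over the real field this follows from a Casimir identity, and over a non-Archimedean field from its analogue for characters of congruence subgroups. A positivity argument then gives density.
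\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A density theorem says that the orbital integrals through generic points control all equivariant distributions, including those carried by singular orbits. For a group $J$ acting on a space $X$ over a local field, a character $\theta$ of $J$, and a test function $\phi$ on $X$, one asks whether
\[
 \text{all regular orbital integrals of $\phi$ vanish}
 \quad\Longrightarrow\quad T(\phi)=0
\]
for every $(J,\theta)$-equivariant distribution $T$. A comparison of trace formulas matches test functions through their regular orbital integrals alone. Density guarantees that the spectral terms and the singular geometric terms do not depend on the choice of a matching function.

In trace formulas of Kuznetsov type, $J$ is a maximal unipotent subgroup of a reductive group, $\theta$ is generic, and the orbital integrals are called Kloosterman integrals. We prove density in this setting for all unimodular quasi-affine homogeneous spaces, over all local fields of characteristic zero. We begin with the conjecture and the earlier results.

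\subsection{Related work}

For the conjugation action of a $p$-adic group, density is a theorem of Harish-Chandra~\cite[Theorem~3.1]{HC}. For Kloosterman integrals on $\GL_n$ and on Hermitian matrices it was proved by Jacquet~\cite{J1,J2} over non-Archimedean fields, and by Aizenbud and Gourevitch~\cite{AGtransfer} over Archimedean fields. Those proofs use the matrix structure of the two spaces.

Aizenbud, Gourevitch and Sayag~\cite[\S1.7]{AGS} conjectured a general statement. Let $G$ be a quasi-split $p$-adic group, $H$ a reductive spherical subgroup, and $\psi$ a generic character of the unipotent radical $N$ of a Borel subgroup. Their conjecture is that the orbital integrals through points of the open Borel orbits span a dense subspace of the $(N,\psi)$-equivariant distributions on $G/H$.

The results towards this conjecture concern eigendistributions. Extending the work of Shalika~\cite{Shalika}, Aizenbud and Gourevitch~\cite[Theorem~A]{AGvan} showed that an equivariant eigendistribution on a spherical space of a split real group is determined by its restriction to the open Borel orbits. A $p$-adic version, under a condition that holds for the group case and for Galois pairs, is proved in~\cite{AGK}. Such a statement does not by itself make the distribution a limit of orbital integrals. That conclusion is known for the Bessel distributions of irreducible representations of split $p$-adic groups, by the recent regularity theorem of Cai, Chai, Liu and Yang~\cite{CCLY}; see also~\cite{Baruch,Miao,CCL}. We know of no earlier proof of the conjecture in general, or of its Archimedean analogue for general groups.

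Our method comes from the proof of multiplicity one for the unitary Ginzburg--Rallis model by Ge, Mukherjee and Zhai~\cite{GMZ}, which develops~\cite{Shalika,JSZ}. They write the Casimir operator, acting on equivariant distributions, as a vector field transverse to the boundary plus a tangential operator~\cite[Lemmas~6.1 and~6.2]{GMZ}. It therefore raises the order of normal differentiation, which is impossible for an eigendistribution. We observe that no eigenvalue equation is needed: it is enough that the orders remain bounded. We then construct distributions with this property from arbitrary test functions.

\subsection{Main results}

Let $F$ be a local field of characteristic zero and $\mathbf G$ a connected reductive $F$-group. We use plain letters for $F$-points. Let $\mathbf P=\mathbf M\mathbf N$ be a minimal parabolic $F$-subgroup and $\psi$ a generic unitary character of $N$. A \emph{Whittaker functional} on a smooth representation $\pi$ is a linear form $T$ with $T(\pi(n)v)=\psi(n)T(v)$ for $n\in N$. It is required to be continuous when $F$ is Archimedean.

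Let $\mathbf H\subset\mathbf G$ be a closed $F$-subgroup such that $\mathbf H\backslash\mathbf G$ is quasi-affine and $H$ is unimodular. Every reductive subgroup qualifies. Fix a unitary character $\chi$ of $H$ and put $X=H\backslash G$. The group $G$ acts by right translation on the Schwartz space $\Sc(X,\chi)$, defined in Section~\ref{subsec:notation}, and on its completion $L^2(X,\chi)$. Call $g\in G$ \emph{free} if $N\cap g^{-1}Hg=\{1\}$. For such $g$ the Kloosterman integral
\[
 O_g(\phi)=\int_N\phi(gn)\psi(n)^{-1}\,dn
\]
converges absolutely. Finally, fix a decomposition $L^2(X,\chi)=\int^\oplus\HH_z\,dz$ into irreducible representations, and write $\phi_z$ for the components of $\phi$.

\begin{theorem}\label{thm:main}
Let $\mathbf U\subset\mathbf G$ be a nonempty Zariski open subset. For $\phi\in\Sc(X,\chi)$ the following conditions are equivalent.
\begin{enumerate}
\item[(a)] $O_g(\phi)=0$ for every free $g\in\mathbf U(F)$.
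\item[(b)] For almost every $z$, all Whittaker functionals on $\HH_z^\infty$ vanish on $\phi_z$.
\item[(c)] All Whittaker functionals on $\Sc(X,\chi)$ vanish on $\phi$.
\end{enumerate}
\end{theorem}

The implication (a)$\Rightarrow$(c) is equivalent to the weak density of the span of the $O_g$. Taking for $\mathbf U$ the preimage of the open Borel orbit proves the conjecture of~\cite{AGS}. Notice that $\mathbf G$ need not be quasi-split, $\mathbf H$ need not be spherical, and the residue characteristic is arbitrary. We record two consequences.

\begin{corollary}\label{cor:group}
Let $\psi_1,\psi_2$ be generic characters of $N$. The Kloosterman integrals through points of the open Bruhat cell span a dense subspace of the $(N\times N,\psi_1\boxtimes\psi_2)$-equivariant distributions on $G$ (tempered distributions if $F$ is Archimedean).
\end{corollary}

\begin{corollary}\label{cor:generic}
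If $G$ has no free element, then no quotient of $\Sc(X,\chi)$ has a nonzero Whittaker functional. If $G$ has a free element, then the set of $z$ for which $\HH_z^\infty$ has a nonzero Whittaker functional is not a null set.
\end{corollary}

For symmetric spaces, compare the second corollary with~\cite{Prasad}. We derive Theorem~\ref{thm:main} from two statements about the regularized integral
\begin{equation}\label{eq:beta}
 \beta(v,w)=\lim_{i\to\infty}\int_N\kappa_i(n)\,\psi(n)^{-1}\langle\pi(n)v,w\rangle\,dn .
\end{equation}
Here $(\pi,\HH)$ is a unitary representation, and $\kappa_i\to1$ are the cutoff functions of Section~\ref{subsec:notation}.

\begin{theorem}\label{thm:positive}
The limit~\eqref{eq:beta} exists for $v,w\in\HH^\infty$. It is a positive semidefinite Hermitian form, and $\beta(\cdot,w)$ is a Whittaker functional. If $\beta(v,v)=0$, then all Whittaker functionals on $\HH^\infty$ vanish on $v$. If moreover $\HH=L^2(X,\chi)$ and $v\in\Sc(X,\chi)$, then all Whittaker functionals on $\Sc(X,\chi)$ vanish on $v$.
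\end{theorem}

For $\varphi\in C_c^\infty(G)$ put $\varphi_H(g)=\int_H\varphi(hg)\chi(h)^{-1}dh$. To $\phi\in\Sc(X,\chi)$ we attach the distribution
\[
 T_\phi(\varphi)=\beta(\varphi_H,\phi)
\]
on $G$. It is $(H,\chi)$-equivariant on the left and $(N,\psi)$-equivariant on the right.

\begin{theorem}\label{thm:support}
If $T_\phi\neq0$, then its support is Zariski dense in $\mathbf G$.
\end{theorem}

\subsection{Outline of the proof}

The first two steps are common to all fields. The last three are carried out separately in the two cases.

\paragraph{\textbf{1. The open set.}}
If generic elements are free, then $T_\phi$ is given on a Zariski open set by the function $\overline{O_g(\phi)}$. Otherwise a dimension count shows that generic orbits carry no equivariant distribution. In both cases, condition (a) confines $T_\phi$ to a proper subvariety.

\paragraph{\textbf{2. Conormal vectors.}}
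The character $\psi$ corresponds to a nilpotent element $f\in\g$. Let $\mathbf Z$ be a component of the Zariski closure of $\supp T_\phi$. If $\p$ and $f$ are tangent to $\mathbf Z$, then $\mathbf Z=\mathbf G$, because they generate $\g$.

\paragraph{\textbf{3. The regularized integral.}}
The opposite parabolic acts on $N$ by local transformations, and $\psi$ has no stationary point for this action except the identity. This proves the existence of~\eqref{eq:beta}, with bounds that do not depend on $\pi$.

\paragraph{\textbf{4. The boundary.}}
Over $\R$, these bounds show that all central derivatives of $T_\phi$ have the same bounded order. The Casimir operator would raise the normal order if $f$ were transverse to $\mathbf Z$. Over a non-Archimedean field, we use test functions that oscillate in a normal direction. They transform by characters of congruence subgroups on which the quadratic invariant is large, and $T_\phi$ annihilates such functions.

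\paragraph{\textbf{5. From vanishing to density.}}
The number $\beta(v,v)$ is the normalized squared length of a large $\psi$-average of $v$ over $N$. Averaging does not change the value of a Whittaker functional. Over a non-Archimedean field this completes the proof. Over $\R$ the averages decay too slowly, so we first apply an element of the enveloping algebra that removes the leading terms of their expansion.

\subsection{Organization of the paper}

Section~\ref{sec:background} fixes notation and collects the tools for each kind of field. Section~\ref{sec:orbits} contains the common geometry. Section~\ref{sec:padic} proves the three theorems over non-Archimedean fields. Section~\ref{sec:real} proves them over Archimedean fields and deduces the corollaries.

\section{Acknowledgements}

Besides the Casimir argument of~\cite{Shalika,JSZ,GMZ}, this paper borrows the following ideas. The use of nilpotent conormal vectors comes from~\cite{AGvan,AGK}. The form $\beta$ appears in~\cite[\S6.3]{SV} and~\cite[\S2]{LM}, and for quasi-split groups the stabilization in Lemma~\ref{lem:stable} is contained in~\cite[Proposition~2.3]{LM}. The congruence subgroups in Section~\ref{subsec:howe} and the argument with dual lattices go back to Howe, Rodier, and M\oe glin and Waldspurger~\cite{Howe,Rodier,MW}. The element in Lemma~\ref{lem:skryabin} is a Whittaker analogue of an extremal projector.

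\section{Notation and background}\label{sec:background}

We regard complex groups as real groups by restriction of scalars. Thus $F$ is either $\R$ or non-Archimedean.

\subsection{Notation}\label{subsec:notation}

Gothic letters denote Lie algebras over $F$. Fix a nontrivial additive character $\psi_F$, with $\psi_F(x)=e^{2\pi ix}$ over $\R$. Fix a nondegenerate invariant symmetric form $B$ on $\g$ that extends the Killing form of $[\g,\g]$.

Grade $\g=\bigoplus_j\g_j$ by the height of the roots of the maximal split torus of $\mathbf M$. Then $\m=\g_0$, $\n=\g_{>0}$ and $\bar\p=\g_{\le0}$. We write $y_j$ for the component of $y$ in $\g_j$. That $\psi$ is generic means that
\[
 \psi=\psi_F\circ\lambda,\qquad \lambda(\exp Y)=B(f,Y),\qquad f=\sum_{\alpha\text{ simple}}f_\alpha,\quad 0\ne f_\alpha\in\g_{-\alpha}.
\]

By the Jacobson--Morozov theorem, $f_\alpha$ lies in an $\mathfrak{sl}_2$-triple $(e_\alpha,h_\alpha,f_\alpha)$ with $e_\alpha\in\g_\alpha$. The element $h_\alpha\in\m$ is split over $F$, and is therefore the coroot of $\alpha$. Choose $c_\alpha$ so that every simple root takes the value $2$ on $\sum c_\alpha h_\alpha$. Then $(\sum c_\alpha e_\alpha,\sum c_\alpha h_\alpha,f)$ is an $\mathfrak{sl}_2$-triple. In particular $f$ is an even nilpotent element, and there is a cocharacter $a(t)$ acting on $\g_j$ by $t^{2j}$.

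We use two elementary facts. First, $\ad f$ is injective on $\n$. Looking at lowest components gives
\begin{equation}\label{eq:injective}
 \ad y\text{ is injective on }\n,\quad\text{equivalently}\quad [\g,y]+\p=\g,\qquad(y\in f+\p).
\end{equation}
Second, an element $y$ of $\p$ or $\bar\p$ has the same polynomial invariants as $y_0$. Since $\mathbf P$ is minimal, $\m$ has no nonzero nilpotent element. Hence
\begin{equation}\label{eq:nilpotent}
 y\in\p\cup\bar\p\text{ is nilpotent if and only if }y_0=0 .
\end{equation}

Let $d_r$ be the automorphism of $N$ acting on $\g_j$ by $r^j$. Thus $\lambda(d_rn)=r\lambda(n)$, and $d_{t^2}$ is conjugation by $a(t)$. The cutoffs in~\eqref{eq:beta} are $\kappa_i=\kappa\circ d_{r_i}^{-1}$. Over $\R$ we take $r_i=2^i$ and $\kappa\in C_c^\infty(N)$ equal to $1$ near the identity. Otherwise we take $r_i=\varpi^{-2i}$, where $\varpi$ is a uniformizer, and $\kappa$ is the characteristic function of a subgroup $N_0$ which is the exponential of a small graded lattice in $\n$.

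Elements of $\Sc(X,\chi)$ are smooth functions on $G$ with $\phi(hg)=\chi(h)\phi(g)$. Over a non-Archimedean field they have compact support modulo $H$. The growth condition over $\R$ is given in Section~\ref{subsec:real-background}. We normalize measures so that $\langle\varphi_H,\phi\rangle=\int_G\varphi\bar\phi$. Every smooth function with this equivariance and compact support modulo $H$ is of the form $\varphi_H$.

\begin{lemma}\label{lem:mu}
There is $\mu\in\h^*$ such that $\chi(\exp Y)=\psi_F(\mu(Y))$ for all nilpotent $Y\in\h$.
\end{lemma}
\begin{proof}
Over $\R$, take $\mu=d\chi/2\pi i$. Otherwise choose a Levi decomposition $\mathbf H^\circ=\mathbf L\ltimes\mathbf R$. We have $\chi|_R=\psi_F\circ\nu$ for a unique algebraic homomorphism $\nu:\mathbf R\to\mathbb G_a$. It is $\mathbf L$-invariant, so it extends to $\mathbf H^\circ$ trivially on $\mathbf L$. The character $\chi$ is trivial on unipotent elements of $L$, because each lies in a homomorphic image of the perfect group $\SL_2(F)$. Take $\mu=d\nu$.
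\end{proof}

\subsection{Background over a non-Archimedean local field}

\subsubsection{Character obstruction.}
The next statement follows from~\cite[Theorems~6.9 and~6.15]{BZ}; see~\cite[Lemma~3.1]{GMZ}.

\begin{lemma}\label{lem:BZ}
Let the $F$-points $J$ of a linear algebraic group act algebraically on the $F$-points of a variety. Let $V$ be an invariant open subset and $\theta$ a smooth character of $J$. If the stabilizer of each point of $V$ contains a unipotent element on which $\theta$ is nontrivial, then $V$ carries no nonzero $(J,\theta)$-equivariant distribution.
\end{lemma}

\subsubsection{Congruence subgroups.}
Fix a graded lattice $L=\bigoplus L_j$ in $\g$. For large $k$, the set $\exp(\varpi^kL)$ is a compact open subgroup. It is the product of the exponentials of the intersections of $\varpi^kL$ with $\n$, $\m$ and $\bar\n$. The Campbell--Hausdorff formula gives a constant $c$ such that
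\begin{equation}\label{eq:CH}
 \log(\exp Y\exp Y')\in Y+Y'+\varpi^{2k-c}L\qquad(Y,Y'\in\varpi^kL).
\end{equation}
For a lattice $L'$, put $L'^\perp=\{y:\psi_F(B(y,L'))=1\}$.

\subsection{Background over an Archimedean local field}\label{subsec:real-background}

\subsubsection{Sobolev norms and Schwartz functions.}
Write $\mathcal U$ for the enveloping algebra of $\g_\C$. For a smooth vector of a unitary representation, put $\|v\|_k^2=\sum_y\|\pi(y)v\|^2$, where $y$ runs through a fixed basis of the elements of degree at most $k$ in $\mathcal U$. Fix an algebraic norm $\|g\|\ge1$ on $G$, and set $\|Hg\|=\inf_h\|hg\|$. The space $\Sc(X,\chi)$ is defined by the finiteness of all the norms
\[
 \|\phi\|_{k,l}^2=\sum_y\int_X|\pi(y)\phi|^2\,\|x\|^{2l}\,dx .
\]
By Sobolev's lemma, its elements decay faster than every power of $\|x\|$. The elements with compact support modulo $H$ are dense. There are constants $C=C(k,l)$ with
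\begin{equation}\label{eq:norms}
 \|\pi(g)w\|_{k,l}\ll\|g\|^{C}\|w\|_{k,l},\qquad
 \|w\|_{k,l}\ll\|w\|^{1/4}\|w\|_{2k,2l}^{3/4}.
\end{equation}
The second inequality follows from $\|w\|_{k,l}^2\le\|w\|_{k}\|w\|_{k,2l}$ and $\|\pi(y)w\|^2=\langle\pi(y^*y)w,w\rangle$. With $l=0$, both inequalities hold in every unitary representation.

\subsubsection{Normal order.}
Suppose that $g\in\supp T$ and that, near $g$, the distribution $T$ is supported on a submanifold $Z$. In coordinates $(x,t)$ with $Z=\{t=0\}$, we have
\[
 T=\sum_{|\gamma|\le m}T_\gamma(x)\,\partial_t^\gamma\delta(t).
\]
Let $\ord_gT$ be the least $m$ that works in some neighborhood of $g$. It is at most the order of $T$ as a distribution. An operator is \emph{tangential} if it is generated by functions and by vector fields tangent to $Z$.

\begin{lemma}\label{lem:order}
If $D$ has order $d$ and its principal symbol is not identically zero on the conormal space of $Z$ at $g$, then $\ord_g(T\circ D)=\ord_gT+d$. If $D$ is a nonzero multiple of a vector field transverse to $Z$ at $g$, plus a tangential operator, then $\ord_g(T\circ D)=\ord_gT+1$.
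\end{lemma}
\begin{proof}
Put $m=\ord_gT$. The leading part $\sum_{|\gamma|=m}T_\gamma\zeta^\gamma$ is nonzero in every neighborhood of $g$. Up to sign, $D$ multiplies it by the restriction of its symbol to the conormal bundle. Near $g$, this multiplication is an injective map between bundles of homogeneous polynomials. Tangential operators do not raise the normal order, so the second assertion follows from the first. Compare~\cite[Lemmas~2.2 and~3.2]{JSZ}.
\end{proof}

\subsubsection{Whittaker vectors.}
Let $I$ be the ideal of $U(\n_\C)$ generated by the elements $E-d\psi(E)$, $E\in\n$. Consider finitely generated $\mathcal U$-modules on which these elements act locally nilpotently. Since $f$ is even, Skryabin's theorem~\cite[Theorem~6.1]{GG} applies to them. It says that taking the vectors killed by $I$ is an equivalence onto the category of finitely generated modules over the finite $W$-algebra. In particular, this functor is exact. The case of a principal nilpotent element is due to Kostant~\cite{Kostant}.

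\begin{lemma}\label{lem:skryabin}
For each $m\ge1$ there is $u\in\mathcal U$ with $u-1\in I\mathcal U$ and $uI\subset I^m\mathcal U$.
\end{lemma}
\begin{proof}
Since $\ad\n$ is locally nilpotent on $\mathcal U$, the surjection $\mathcal U/\mathcal UI^m\to\mathcal U/\mathcal UI$ lies in the above category. By exactness, the class of $1$ lifts to a vector killed by $I$. This gives $u'\in1+\mathcal UI$ with $Iu'\subset\mathcal UI^m$. Make this construction for $\psi^{-1}$, and apply the anti-automorphism of $\mathcal U$ extending $Y\mapsto-Y$.
\end{proof}

\section{Orbit decomposition}\label{sec:orbits}

This section contains the geometry used for both kinds of fields. Proposition~\ref{prop:open} uses the existence and equivariance of $\beta$. These are proved in Sections~\ref{subsec:stable} and~\ref{subsec:regularized}, using only Lemma~\ref{lem:dressing} from the present section.

\subsection{Generic double cosets}

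For $g\in\mathbf G$ put $\n_g=\n\cap\Ad(g^{-1})\h$. Unipotent groups are connected in characteristic zero, so $g\in G$ is free exactly when $\n_g=0$. Call $g$ \emph{relevant} if $\mu(\Ad(g)Y)=B(f,Y)$ for all $Y\in\n_g$.

\begin{lemma}\label{lem:generic}
There is a nonempty Zariski open subset of $\mathbf G$ on which either $\n_g=0$, or $\dim\n_g$ is constant and no point is relevant.
\end{lemma}
\begin{proof}
Work over an algebraic closure of $F$, and consider
\[
 \Lambda=\{(g,y)\in\mathbf G\times\g:\ B(y,\cdot)|_\h=\mu,\ \Ad(g^{-1})y\in f+\p\}.
\]
By~\eqref{eq:injective}, the fiber over a given $y$ is empty or has dimension $\dim\g-\dim\n$. Hence
\[
 \dim\Lambda\le2\dim\g-\dim\h-\dim\n.
\]
The fiber over $g$ is nonempty exactly when $g$ is relevant, and its dimension is then
\[
 \dim\g-\dim\h-\dim\n+\dim\n_g .
\]
So the relevant points with $\n_g\neq0$ are not Zariski dense. The lemma follows, since $\dim\n_g$ is generically constant.
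\end{proof}

\begin{lemma}\label{lem:convergence}
For free $g$, the integral $O_g$ converges absolutely and is a Whittaker functional on $\Sc(X,\chi)$. If free elements exist, then $\int_N|\phi(gn)|\,dn$ is locally bounded on the $F$-points of a nonempty Zariski open subset of $\mathbf G$.
\end{lemma}
\begin{proof}
Embed $\mathbf H\backslash\mathbf G$ in an affine $\mathbf G$-variety. Orbits of unipotent groups in affine varieties are closed, so $n\mapsto Hgn$ is a closed immersion. The coordinates of $n$ are therefore polynomials in the values of finitely many regular functions at $Hgn$. This gives convergence and continuity. The same argument at the generic point of $\mathbf G$ shows that the coefficients of these polynomials can be chosen rational in $g$. They are locally bounded away from their poles.
\end{proof}

\begin{proposition}\label{prop:open}
If $\phi$ satisfies condition \textup{(a)} of Theorem~\ref{thm:main}, then $\supp T_\phi$ is not Zariski dense.
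\end{proposition}
\begin{proof}
Suppose first that generic elements are free. Intersect $\mathbf U$ with the open set of Lemma~\ref{lem:convergence} and with the free locus. For $\varphi$ supported in this intersection, dominated convergence gives
\[
 T_\phi(\varphi)=\int_N\psi(n)^{-1}\int_G\varphi(gn)\overline{\phi(g)}\,dg\,dn
 =\int_G\varphi(g)\overline{O_g(\phi)}\,dg=0 .
\]

Otherwise, let $V$ be the set of $F$-points of the open set in Lemma~\ref{lem:generic}. By Lemma~\ref{lem:mu}, for each $g\in V$ there is $n\in N\cap g^{-1}Hg$ with $\chi(gng^{-1})\ne\psi(n)$. If $F$ is non-Archimedean, Lemma~\ref{lem:BZ} shows that $T_\phi$ vanishes on $HVN$.

If $F=\R$, choose locally on $V$ a smooth family $Y(g)\in\n_g$ for which
\[
 b(g)=d\psi(Y(g))-d\chi(\Ad(g)Y(g))
\]
does not vanish. The vector field $\xi(g)=gY(g)$ is a combination, with smooth coefficients, of left-invariant fields from $\n$. It is also such a combination of right-invariant fields from $\h$. All these fields preserve Haar measure. Computing $T_\phi(\operatorname{div}(\varphi\xi))$ by right equivariance and by left equivariance gives $T_\phi(b\varphi)=0$. Thus $T_\phi$ vanishes on $V$.
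\end{proof}

\subsection{Conormal vectors to the support}\label{subsec:conormal}

Suppose that $T_\phi\ne0$. Let $\mathbf Z$ be an irreducible component of the Zariski closure of its support. It is stable under right multiplication by $\mathbf N$. Let $\Sigma$ be the set of points of $\supp T_\phi$ that are smooth points of $\mathbf Z$ and lie on no other component. Then $\Sigma$ is Zariski dense in $\mathbf Z$. Near each point of $\Sigma$, the distribution $T_\phi$ is supported on the submanifold $Z=\mathbf Z(F)$.

For $g\in\Sigma$ we identify the conormal space with
\[
 C_g=\{y\in\g:\ B(y,Y)=0\text{ whenever }gY\in T_gZ\}.
\]
Since $\n$ is tangent to $Z$, we have $C_g\subset\p$. Consider the following conditions.
\begin{enumerate}
\item[(I)] $y_0=0$ for all $g\in\Sigma$ and $y\in C_g$.
\item[(II)] $B(f,y)=0$ for all $g\in\Sigma$ and $y\in C_g$.
\end{enumerate}

\begin{lemma}\label{lem:tangent}
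If \textup{(I)} holds, then $\mathbf Z$ is stable under right multiplication by $\mathbf P$. If \textup{(II)} also holds, then $\mathbf Z=\mathbf G$.
\end{lemma}
\begin{proof}
The elements of $\g$ whose left-invariant vector fields are tangent to $\mathbf Z$ form a subalgebra. Tangency can be checked on the dense set $\Sigma$. Under (I) this subalgebra contains $\p$, so it is a standard parabolic subalgebra. Under (II) it contains $f$, and hence each $f_\alpha$. It is then equal to $\g$.
\end{proof}

\subsection{The action of the opposite parabolic on $N$}

View $N$ as the open cell of $G/\bar P$. An element $Y\in\bar\p$ induces a vector field $\xi_Y$ on $N$. Explicitly, if $\Ad(n^{-1})Y=Y'(n)+Y''(n)$ with $Y'(n)\in\n$ and $Y''(n)\in\bar\p$, then $\xi_Y(n)=nY'(n)$.

\begin{lemma}\label{lem:dressing}
For every $n\in N\setminus\{1\}$ there is $Y\in\bar\p$ with $(\xi_Y\lambda)(n)\ne0$.
\end{lemma}
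\begin{proof}
Since $B(f,\bar\p)=0$, we have
\[
 (\xi_Y\lambda)(n)=B(f,Y'(n))=B(\Ad(n)f,Y).
\]
If this vanishes for all $Y\in\bar\p$, then $\Ad(n)f\in\bar\n\cap(f+\p)=\{f\}$. By~\eqref{eq:injective}, this forces $n=1$.
\end{proof}

\section{Density over a non-Archimedean local field}\label{sec:padic}

In this section $F$ is non-Archimedean. We first prove Theorem~\ref{thm:positive}, and then verify conditions (I) and (II).

\subsection{The stable integral}\label{subsec:stable}

Put $N_i=d_{r_i}N_0$. These compact open subgroups increase and exhaust $N$.

\begin{lemma}\label{lem:stable}
Let $v,w\in\HH$ be fixed by a compact open subgroup $K$. Then the integral in~\eqref{eq:beta} is independent of $i$ beyond a bound that depends only on $K$.
\end{lemma}
\begin{proof}
Put $C=N_0\setminus d_{\varpi^2}N_0$, a compact open set not containing $1$. We must show that the integral over $d_{r_i}C$ vanishes for large $i$. Let $a=a(\varpi^{-i})$. After conjugation, this integral is a multiple of
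\[
 \int_C\psi_F(-r_i\lambda(n))\,c(n)\,dn,\qquad
 c(g)=\langle\pi(g)\pi(a^{-1})v,\pi(a^{-1})w\rangle .
\]
Let $Q\subset K\cap\bar P$ be the exponential of a small graded lattice in $\bar\p$. Since $aQa^{-1}\subset Q$, the function $c$ is bi-invariant under $Q$ for every $i\ge0$.

There is an open subgroup $Q'\subset Q$ such that, for $b\in Q'$ and $n\in C$, we have $bn=(b\cdot n)b'$ with $b\cdot n\in C$ and $b'\in Q$. This action of $Q'$ on $C$ preserves $c$. It also preserves Haar measure, since its Jacobian is a modulus character evaluated at $b'$. We may therefore replace $\psi_F(-r_i\lambda(n))$ by
\[
 \frac1{\vol(Q')}\int_{Q'}\psi_F(-r_i\lambda(b\cdot n))\,db .
\]
By Lemma~\ref{lem:dressing}, the map $(b,n)\mapsto(\lambda(b\cdot n),n)$ is a submersion. It pushes Haar measure forward to a locally constant density with compact support on $F\times C$. The displayed average is a partial Fourier transform of that density, so it vanishes identically for large $i$.
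\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
Existence and equivariance follow from the lemma. The operator
\[
 A_i=\vol(N_i)^{-1}\int_{N_i}\psi(n)^{-1}\pi(n)\,dn
\]
is an orthogonal projection. Hence $\beta(v,v)=\vol(N_i)\|A_iv\|^2\ge0$ for large $i$. If $\beta(v,v)=0$, then $A_iv=0$. The vector $A_iv$ is a finite linear combination of translates of $v$. Thus $T(v)=T(A_iv)=0$ for every Whittaker functional $T$ on any smooth subrepresentation containing $v$.
\end{proof}

\subsection{Characters of congruence subgroups}\label{subsec:howe}

For a large integer $m$, put
\[
 \epsilon=|\varpi|^m,\quad r=\varpi^{-6m},\quad a=a(\varpi^{-3m}),\quad
 L^{(m)}=\varpi^{4m}\Ad(a)L .
\]
Set $J_m=\exp L^{(m)}$ and $Q_m=J_m\cap\bar P$. An element $Y\in L^{(m)}$ satisfies
\begin{equation}\label{eq:sizes}
 Y_0=O(\epsilon^4),\qquad Y_{-1}=O(\epsilon^{10}),\qquad Y_{-j}=O(\epsilon^{16})\quad(j\ge2).
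\end{equation}
For $y\in\p$ define
\[
 y^{(m)}=r\Ad(a)(f+y)=f+ry_0+r^2y_1+\cdots,\qquad
 \theta_y(\exp Y)=\psi_F(B(y^{(m)},Y)).
\]
By~\eqref{eq:CH}, for $y$ in a fixed compact set and $m$ large, $\theta_y$ is a character of $J_m$. It agrees with $\psi$ on $J_m\cap N$. The next lemma takes the place of the Casimir equation.

\begin{lemma}\label{lem:howe}
Let $C\subset\p$ be a compact set such that $f+y$ is not nilpotent for any $y\in C$. For all large $m$ the following holds. If $y\in C$ and $\varphi\in C_c^\infty(G)$ satisfies $\varphi(gb)=\theta_y(b)\varphi(g)$ for all $b\in Q_m$, then $T_\phi(\varphi)=0$.
\end{lemma}
\begin{proof}
We have $J_m=(J_m\cap N)Q_m$. So averaging $\varphi$ over $J_m$ against $\theta_y^{-1}$ does not change $T_\phi(\varphi)$, and we may assume that $\varphi$ transforms by $\theta_y$ under all of $J_m$. It suffices to show that $\varphi_H$ is orthogonal to every translate $\pi(g)\phi$.

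Let $L'$ be a small lattice such that $\exp L'$ fixes $\phi$. If $\langle\varphi_H,\pi(g)\phi\rangle\ne0$, then $\theta_y$ is trivial on $\exp(L^{(m)}\cap\Ad(g)L')$. Hence $y^{(m)}\in(L^{(m)})^\perp+\Ad(g)L'^\perp$, that is,
\[
 f+y\in\varpi^{2m}L^\perp+\varpi^{6m}\Ad(a^{-1}g)L'^\perp .
\]
Every homogeneous invariant polynomial of positive degree is then $O(\epsilon^2)$ at $f+y$, uniformly in $g$ and in $y\in C$. For large $m$ this contradicts the hypothesis on $C$.
\end{proof}

\subsection{The boundary}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
Use the notation of Section~\ref{subsec:conormal}. Fix $g_0\in\Sigma$ and a nonzero vector of $C_{g_0}$. Choose local analytic equations $s_1,\dots,s_c$ for $Z$, with independent differentials, such that $ds_1$ corresponds to this vector at $g_0$. Define $y(g)\in\g$ by $B(y(g),Y)=ds_1(gY)$. Let $V$ be a small compact open neighborhood of $g_0$, and let $\varphi\in C_c^\infty(V)$. For large $m$, both $V$ and $\varphi$ are invariant under right translation by $Q_m$.

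Suppose first that $y_0(g_0)\ne0$. After shrinking $V$, the element $f+y_0(g)$ is not nilpotent for any $g\in V$, by~\eqref{eq:nilpotent}. The function $\varphi_m=\varphi\cdot\psi_F(rs_1)$ equals $\varphi$ near $Z$, so $T_\phi(\varphi)=T_\phi(\varphi_m)$. For $\exp Y\in Q_m$, Taylor's formula and~\eqref{eq:sizes} give
\[
 rs_1(g\exp Y)=rs_1(g)+rB(y_0(g),Y)+O(\epsilon^2).
\]
Thus $\varphi_m(gb)=\theta_{y_0(g)}(b)\varphi_m(g)$ for $b\in Q_m$. The character $\theta_{y_0(g)}|_{Q_m}$ is locally constant in $g$, and this identity shows that it is constant on the $Q_m$-orbits in $\supp\varphi_m$. Hence $\varphi_m$ is a finite sum of functions to which Lemma~\ref{lem:howe} applies. So $T_\phi$ vanishes on $V$, contradicting $g_0\in\supp T_\phi$. This proves (I), and $\mathbf Z$ is therefore $\mathbf P$-stable.

Suppose next that $B(f,y(g_0))\ne0$. After shrinking $V$, the quadratic invariant
\[
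 B\bigl(f+y_1(g),f+y_1(g)\bigr)=2B(f,y(g))
\]
does not vanish on $V$, so $f+y_1(g)$ is not nilpotent. This time put
\[
 \varphi_m=\varphi\cdot\psi_F(r^2s_1)\cdot\mathbf 1_{V_m},\qquad
 V_m=\{g\in V:\max_i|s_i(g)|\le\epsilon^9\}.
\]
Again $\varphi_m=\varphi$ near $Z$. Let $g\in V_m$. Since $M$ preserves $Z$, for $Y\in L^{(m)}\cap\m$ we have
\[
 s_i(g\exp Y)=s_i(g)+O(\epsilon^{13}),\qquad y_1(g\exp Y)=y_1(g)+O(\epsilon^4).
\]
For $Y\in L^{(m)}\cap\bar\n$ we have
\[
 s_i(g\exp Y)=s_i(g)+O(\epsilon^{10}),\qquad
 s_1(g\exp Y)=s_1(g)+B(y_1(g),Y)+O(\epsilon^{16}).
\]
Since $|r^2|=\epsilon^{-12}$, these estimates show that, for large $m$, the set $V_m$ is $Q_m$-stable and
\[
 \varphi_m(gb)=\theta_{y_1(g)}(b)\varphi_m(g)\qquad(b\in Q_m).
\]
As before, Lemma~\ref{lem:howe} gives $T_\phi|_V=0$, a contradiction. This proves (II), and Lemma~\ref{lem:tangent} gives $\mathbf Z=\mathbf G$.
\end{proof}

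\subsection{The density theorem}\label{subsec:deduction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume (a). Proposition~\ref{prop:open} and Theorem~\ref{thm:support} give $T_\phi=0$. Hence $\beta(w,\phi)=0$ for all $w\in\Sc(X,\chi)$, and in particular $\beta(\phi,\phi)=0$. By Theorem~\ref{thm:positive}, this last equality implies (c). By Lemma~\ref{lem:convergence}, (c) implies (a). Thus (a) and (c) are both equivalent to $\beta(\phi,\phi)=0$.

Let $\beta_z$ be the form~\eqref{eq:beta} for $\HH_z$. The bound in Lemma~\ref{lem:stable} does not depend on the representation, so
\begin{equation}\label{eq:plancherel}
 \beta(\phi,\phi)=\int\beta_z(\phi_z,\phi_z)\,dz .
\end{equation}
The integrand is nonnegative. By Theorem~\ref{thm:positive}, it vanishes at $z$ exactly when all Whittaker functionals on $\HH_z^\infty$ vanish on $\phi_z$. Hence (b) is also equivalent to $\beta(\phi,\phi)=0$.
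\end{proof}

\section{Density over an Archimedean local field}\label{sec:real}

In this section $F=\R$. Put $D=\sum_{j>0}j\dim\g_j$, so that $d_r$ multiplies Haar measure on $N$ by $r^D$. For smooth vectors $v,w$ write $c_{v,w}(g)=\langle\pi(g)v,w\rangle$. We denote differentiation on the right and on the left by $R$ and $L$, so that
\[
 R(y)c_{v,w}(g)=\langle\pi(g)\pi(y)v,w\rangle,\qquad
 L(y)c_{v,w}(g)=\langle\pi(y)\pi(g)v,w\rangle .
\]

\subsection{The regularized integral}\label{subsec:regularized}

\begin{lemma}\label{lem:shell}
Let $C\subset N\setminus\{1\}$ be compact and $k\ge0$. For $\eta\in C_c^\infty(N)$ supported in $C$ and $r\ge1$,
\[
 \Bigl|\int_N\eta(d_r^{-1}n)\psi(n)^{-1}c_{v,w}(n)\,dn\Bigr|
 \ll r^{D-k}\|\eta\|_{C^k}\|v\|_k\|w\|_k .
\]
The implied constant depends only on $C$ and $k$.
\end{lemma}
\begin{proof}
Put $a=a(\sqrt r)$, $v'=\pi(a^{-1})v$ and $w'=\pi(a^{-1})w$. The integral equals
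\[
 r^D\int_N\eta(n)e^{-2\pi ir\lambda(n)}c_{v',w'}(n)\,dn .
\]
For $Y\in\bar\p$, the definition of $\xi_Y$ gives
\[
 (\xi_Yc_{v',w'})(n)=-\langle\pi(n)v',\pi(Y)w'\rangle-\langle\pi(n)\pi(Y''(n))v',w'\rangle .
\]
Only derivatives from $\bar\p$ occur on the right. Since $\Ad(a)$ does not expand $\bar\p$, for fixed $y\in U(\bar\p)$ of degree at most $k$ we have
\[
 \|\pi(y)v'\|=\|\pi(\Ad(a)y)v\|\ll\|v\|_k,
\]
and similarly for $w'$. By Lemma~\ref{lem:dressing}, some combination $\xi$ of the fields $\xi_Y$, with smooth coefficients, satisfies $\xi\lambda=1$ near $C$. Integrating by parts $k$ times along $\xi$ proves the lemma.
\end{proof}

Call a polynomial $p$ on $N$ \emph{of weight $j$} if $p\circ d_r=r^jp$. For any polynomial $p$ define
\[
 \beta_p(v,w)=\lim_{i\to\infty}\int_N\kappa_i(n)p(n)\psi(n)^{-1}c_{v,w}(n)\,dn .
\]
For $i\ge1$ we have $\kappa_i-\kappa_{i-1}=\kappa'\circ d_{2^i}^{-1}$, where $\kappa'=\kappa-\kappa\circ d_2$ is supported away from $1$. By Lemma~\ref{lem:shell}, the limit exists. For $\beta=\beta_1$ and $k_0=D+1$ we obtain
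\begin{equation}\label{eq:uniform}
 |\beta(v,w)|\ll\|v\|_{k_0}\|w\|_{k_0}.
\end{equation}
The same bound holds for each truncated integral, uniformly in $i$ and $\pi$.

We may integrate by parts in $\beta_p$ along left-invariant and right-invariant vector fields on $N$. Indeed, the terms containing a derivative of $\kappa_i$ tend to zero by Lemma~\ref{lem:shell}. In particular,
\begin{equation}\label{eq:parts}
 \beta_p\bigl((\pi(E)-d\psi(E))v,w\bigr)=-\beta_{R(E)p}(v,w)\qquad(E\in\n).
\end{equation}
Taking $p=1$ shows that $\beta(\cdot,w)$ is a Whittaker functional.

Fix $\eta\in C_c^\infty(N)$ with integral one. For $r\ge1$ put
\[
 A_rv=r^{-D}\int_N\eta(d_r^{-1}n)\psi(n)^{-1}\pi(n)v\,dn .
\]

\begin{lemma}\label{lem:expansion}
There are polynomials $p_j$ of weight $j$, with $p_0$ a positive constant, such that for every $m$ and every smooth vector $v$,
\[
 r^D\|A_rv\|^2=\sum_{j<m}r^{-j}\beta_{p_j}(v,v)+O(r^{-m})\qquad(r\to\infty).
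\]
In particular, $\beta$ is Hermitian and positive semidefinite.
\end{lemma}
\begin{proof}
The left side equals $\int_N\vartheta(d_r^{-1}n)\psi(n)^{-1}c_{v,v}(n)\,dn$, where
\[
 \vartheta(n)=\int_N\eta(n'n)\overline{\eta(n')}\,dn'.
\]
Let $\sum_js^jp_j(n)$ be the Taylor series of $\vartheta(d_sn)$ at $s=0$. Then $p_0=\int|\eta|^2>0$. Put $\vartheta_m=\vartheta-\sum_{j<m}p_j$. The error term is the regularized integral with weight $\vartheta_m\circ d_r^{-1}$, and we split it using
\[
 1=\kappa+\sum_{i\ge1}\kappa'\circ d_{2^i}^{-1}.
\]
The first piece is $O(r^{-m})$ by Taylor's theorem. For every $k$ we have
\[
 \|\kappa'\cdot(\vartheta_m\circ d_s)\|_{C^k}\ll s^m\qquad(s>0).
\]
For bounded $s$ this is again Taylor's theorem. For large $s$ it holds because $\vartheta\circ d_s$ vanishes on $\supp\kappa'$. By Lemma~\ref{lem:shell}, the $i$-th piece is $O\bigl((2^i/r)^m2^{i(D-k)}\bigr)$. Take $k>m+D$ and sum over $i$. The last assertion follows from the case $m=1$.
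\end{proof}

\subsection{Null vectors}

The vanishing of $\beta(v,v)$ removes only the first term of the expansion. The next lemma allows us to remove any number of further terms.

\begin{lemma}\label{lem:projector}
Let $u$ be as in Lemma~\ref{lem:skryabin}, and let $p$ have weight less than $m$. There is $u_p\in\mathcal U$ such that
\[
 \beta_p(\pi(u)v,w)=\beta(v,\pi(u_p)w)
\]
for all smooth vectors $v,w$.
\end{lemma}
\begin{proof}
For $n\in N$ and $c\in C^\infty(G)$ we have $R(u)c(n)=L(\Ad(n)u)c(n)$. Expand $\Ad(n)u$ in a Poincar\'e--Birkhoff--Witt basis, ordered so that the derivatives from $\n$ are applied last. Remove those derivatives by integration by parts. We obtain polynomials $q_j$ on $N$ and linearly independent elements $y_j\in U(\bar\p_\C)$ such that
\begin{equation}\label{eq:PBW}
 \int_Np\,\psi^{-1}R(u)c\,dn=\sum_j\int_Nq_j\,\psi^{-1}L(y_j)c\,dn
 \qquad(c\in C_c^\infty(G)).
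\end{equation}
The same steps are valid for the regularized integrals of $c_{v,w}$. They give
\[
 \beta_p(\pi(u)v,w)=\sum_j\beta_{q_j}(v,\pi(y_j^*)w).
\]
It remains to show that each $q_j$ is constant.

In~\eqref{eq:PBW}, replace $c$ by $(R(E)-d\psi(E))c$ with $E\in\n$. The left side becomes zero. Indeed, $uI\subset I^m\mathcal U$, and after integration by parts each factor from $I$ lowers the weight of $p$. The right side becomes
\[
 -\sum_j\int_N(R(E)q_j)\,\psi^{-1}L(y_j)c\,dn .
\]
Multiplication $\bar P\times N\to G$ is an open embedding, so the restrictions of the $L(y_j)c$ to $N$ can be prescribed arbitrarily in $C_c^\infty(N)$. Hence $R(E)q_j=0$ for all $E\in\n$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
Only the assertions about null vectors remain. Suppose that $\beta(v,v)=0$. By the Cauchy--Schwarz inequality, $\beta(v,w)=0$ for all smooth $w$. Let $T$ be a Whittaker functional on $\Sc(X,\chi)$ or on $\HH^\infty$. Choose $k,l$ with $|T(w)|\ll\|w\|_{k,l}$, where $l=0$ in the second case.

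Fix $m$, take $u$ as in Lemma~\ref{lem:skryabin}, and put $v'=\pi(u)v$. Since $u-1\in I\mathcal U$ and $\eta$ has integral one,
\[
 T(v)=T(v')=T(A_rv').
\]
Lemmas~\ref{lem:expansion} and~\ref{lem:projector} give $\|A_rv'\|\ll r^{-m/2}$. The first inequality in~\eqref{eq:norms} gives $\|A_rv'\|_{2k,2l}\ll r^{C}$. Here the exponent $C$ depends on $k$ and $l$ but not on $m$. The second inequality in~\eqref{eq:norms} now yields
\[
 |T(v)|\ll r^{-m/8+3C/4}.
\]
Choose $m>6C$ and let $r\to\infty$.
\end{proof}

\subsection{The Casimir operator and the boundary}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
If $\zeta$ is in the center of $\mathcal U$, then $\pi(\zeta)$ commutes with $\pi(G)$. Hence
\[
 T_\phi\circ R(\zeta)=T_{\pi(\zeta^*)\phi}.
\]
By~\eqref{eq:uniform}, each of these distributions has order at most $k_0$, however large the degree of $\zeta$ is. Use the notation of Section~\ref{subsec:conormal}, and let $g\in\Sigma$.

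Every homogeneous invariant polynomial is the principal symbol of a central element $\zeta$. Suppose that one of positive degree $d$ is not identically zero on $C_g$. Lemma~\ref{lem:order} then gives
\[
 \ord_g\bigl(T_\phi\circ R(\zeta^j)\bigr)=\ord_gT_\phi+jd\qquad(j\ge1),
\]
which exceeds $k_0$ for large $j$. So $C_g$ consists of nilpotent elements, and (I) follows from~\eqref{eq:nilpotent}. In particular, $\m$ is tangent to $Z$.

Let $\Omega$ be the Casimir element of $B$, and let $(E_j)$ and $(F_j)$ be dual bases of $\n$ and $\bar\n$. As in~\cite[Lemma~6.1]{GMZ}, we have $\Omega=2\sum_jE_jF_j+D_M$ with $D_M\in U(\m_\C)$. Moreover $\sum_jd\psi(E_j)F_j=2\pi if$. Therefore every right $(N,\psi)$-equivariant distribution $T$ satisfies
\[
 T\circ R(\Omega)=T\circ R(4\pi if+D_M).
\]
The operator $R(D_M)$ is tangential to $Z$, and $T\circ R(\Omega)$ is again equivariant. If $f$ were transverse to $Z$ at $g$, then Lemma~\ref{lem:order} would give
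\[
 \ord_g\bigl(T_\phi\circ R(\Omega^j)\bigr)=\ord_gT_\phi+j\qquad(j\ge1).
\]
This again contradicts the bound $k_0$. Thus (II) holds, and Lemma~\ref{lem:tangent} gives $\mathbf Z=\mathbf G$.
\end{proof}

\subsection{The density theorem and its corollaries}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The argument of Section~\ref{subsec:deduction} applies, with two points to check. First, $T_\phi=0$ implies $\beta(\cdot,\phi)=0$ on $\Sc(X,\chi)$, because the functions $\varphi_H$ are dense and~\eqref{eq:uniform} holds. Second, $\phi_z$ is smooth for almost every $z$, and $\|\phi\|_{k_0}^2=\int\|\phi_z\|_{k_0}^2\,dz$. The uniform bound on the truncated integrals therefore gives~\eqref{eq:plancherel} by dominated convergence.
\end{proof}

In the remaining two proofs, $F$ is any local field of characteristic zero.

\begin{proof}[Proof of Corollary~\ref{cor:group}]
Apply Theorem~\ref{thm:main} to $\mathbf G\times\mathbf G$ and its diagonal subgroup, with $\chi=1$. Take for $\mathbf U$ the preimage of the open Bruhat cell, on which $N\times N$ acts freely. The Hahn--Banach theorem turns (a)$\Rightarrow$(c) into weak density.
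\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:generic}]
If there is no free element, condition (a) holds for every $\phi$. Hence so does (c), which proves the first assertion. If $g$ is free, its $N$-orbit is a closed submanifold of $X$, so there is $\phi\in\Sc(X,\chi)$ with $O_g(\phi)\ne0$. For this $\phi$ condition (c) fails, and therefore (b) fails.
\end{proof}

\end{document}
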